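\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\lbd}{\underline{\dim}_B}
\newcommand{\ubd}{\overline{\dim}_B}

\title[Self-affine sets and horseshoes without box dimension]{Self-affine sets and horseshoes without box dimension, and the failure of dimension product structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give six explicit affine contractions of the plane whose attractor has different lower and upper box dimensions. This disproves the folklore conjecture that every self-affine set has a box dimension. As a first application, every closed manifold of dimension at least four carries a $C^\infty$ diffeomorphism with a horseshoe that has no box dimension. As a second, the dimension of a horseshoe need not be the sum of the dimensions of its stable and unstable slices, for upper box dimension or for Hausdorff dimension. Finally, $q=1$ is the only order $q\geq0$ for which the R\'enyi dimension of a self-affine measure always exists, and the SRB measure of a smooth hyperbolic attractor need not have a correlation dimension.
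\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Motivation}\label{moti}
A dimension is obtained by counting at a small scale $r$ and letting $r\to0$. For an invariant set or measure of a smooth map, one wants to know that the limit exists, and that the count splits into a product of counts along the invariant directions.

For the typical points of an invariant measure of a $C^{1+\gamma}$ diffeomorphism, both statements hold. Ledrappier and Young \cite{LY} proved that the conditional measures on unstable and strong unstable leaves are exact dimensional. Barreira, Pesin and Schmeling \cite{BPS} proved that an ergodic hyperbolic measure is exact dimensional, and is asymptotically the product of its stable and unstable conditionals. This settled the conjecture of Eckmann and Ruelle \cite{ER}. Ben Ovadia \cite{BO}, whose paper is our starting point, carried the product structure inside an unstable leaf, where a count of small balls factors into a count of tubes and a count of transverse balls.

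All of these theorems count only after a set of small measure has been discarded. This is not allowed for the box dimension of an invariant set, nor for the correlation dimension \cite{GP}, which is the one usually computed from data. So we ask what remains true when nothing is discarded.
\begin{enumerate}
\item[Q1:] Does a locally maximal hyperbolic set have a box dimension? Does a self-affine set, which is the linear model of its slices?
\item[Q2:] Is the dimension of such a hyperbolic set the sum of the dimensions of its stable and unstable slices?
\item[Q3:] Do its natural measures have a correlation dimension, or more generally R\'enyi dimensions of order $q\neq1$?
\end{enumerate}

In conformal situations the answers are positive. Self-similar sets have a box dimension, whatever their overlaps \cite{Fa89}, and self-conformal measures have R\'enyi dimensions of all positive orders \cite{PS}. For surface horseshoes see \cite{PV}, and for Gibbs measures of conformal systems see \cite{Pe}.

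It is a long-standing folklore conjecture that every self-affine set has a box dimension (see \cite{Ju}). It holds for almost all translations when the norms are small \cite{Fa88}, for the standard classes of carpets \cite{LG,FW,Ba}, and for strongly irreducible planar systems under separation assumptions \cite{BHR,HR}. For recent work on non-linear planar systems see \cite{LPTX}. The closest negative results that we know of concern other classes of sets. Jurga \cite{Ju} constructed a compact set without box dimension that is invariant under an expanding toral map but is not locally maximal. Baker, Banaji, Feng, Lai and Xiong \cite{BBFLX} constructed such an attractor for a system of bi-Lipschitz contractions.

Question Q2 is due to Hasselblatt and Schmeling \cite{HS}. They conjectured a positive answer for Hausdorff or upper box dimension, at least generically or under mild hypotheses, and proved it for a class of solenoids (see also \cite{MPR}). The difficulty addressed in those works is that the holonomies need not be Lipschitz. As for Q3, the dimension of order $q=1$ exists for every exact dimensional measure \cite{Yo}, hence for ergodic hyperbolic measures and, by \cite{Fe}, for self-affine measures.

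\medskip
We answer all three questions negatively. Here is the mechanism, in heuristic form. A one-dimensional direction with Lyapunov exponent $\chi$ can display at most $\chi$ units of entropy per iterate. Suppose that an orbit spends a long time in a region which sends more entropy than this into the direction, and then a comparable time in a region which sends less. The surplus from the first stretch may be destroyed by exact overlaps. It may also survive, and become visible during the second stretch. A typical orbit has no such long stretches, but the orbits that have them can dominate a box count. With digits of the form $u+tv$, the surplus is destroyed when $t$ is rational, and it survives at the scales where $t$ is far from the rationals. A Liouville number alternates between the two behaviours.

Three ingredients come from earlier work. The contrast between rational and irrational $t$ for such digits is classical in the study of projections of Cantor sets \cite{Ke}. Baker, Fraser and M\'ath\'e \cite{BFM} used combs of segments to make the box dimension of an \emph{inhomogeneous} self-similar set depend on the spacing of finite sums. Digit frequencies that are periodic in the logarithm of time, which we use in \S\ref{haus}, were introduced by Das and Simmons \cite{DS}.

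\subsection{Main results}
\begin{enumerate}
\item Let $t\in(0,1)$ be any Liouville number, for instance $t=\sum_{k\ge1}10^{-k!}$. Let $K\subset\R^2$ be the attractor of the six maps
\begin{align*}
(x,y)&\mapsto\Big(\frac x4,\ \frac{y+e}2\Big),&& e\in\{0,1,t,1+t\},\\
(x,y)&\mapsto\Big(\frac{x+u}2,\ \frac{x+u}2+\frac{y-x}{2^{30}}\Big),&& u\in\{0,1\}.
\end{align*}
Then $\lbd K\le\frac76<\frac43\le\ubd K$ (Theorem \ref{main}). By \cite{Fa89}, there is no such example on the line.

\item For every $q\geq0$ with $q\neq1$, some self-affine measure in the plane has no R\'enyi dimension of order $q$ (Theorem \ref{renyi}).

\item Every closed manifold of dimension at least four carries a $C^\infty$ diffeomorphism with a horseshoe that has no box dimension. The examples in (2) are likewise realized by measures of maximal entropy of horseshoes (Theorem \ref{horse}).

\item There are horseshoes whose upper box dimension is strictly smaller than the sum of those of their slices, and horseshoes whose Hausdorff dimension is strictly larger than the corresponding sum (Theorem \ref{product}). All their holonomies are translations.

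\item There is a mixing $C^\infty$ hyperbolic attractor whose SRB measure has no correlation dimension (Theorem \ref{srb}).
\end{enumerate}
Item (4) shows that the formula of Hasselblatt and Schmeling needs a hypothesis, and that smoothness, mixing and regular holonomies together do not suffice. It does not address the generic form of their conjecture.

\section{Setup and definitions}

\begin{definition}[Affine systems]
An \emph{affine system} on $\R^k$ is a list $\Phi=(F_i)_{0\le i<N}$, $N\ge2$, of affine contractions with positive determinant. Repetitions are allowed. Its \emph{coding map} is $\pi(\omega):=\lim_nF_{\omega_1}\circ\dots\circ F_{\omega_n}(0)$. Its \emph{self-affine set} $K$ is the image of $\pi$. Its \emph{self-affine measure} $\mu$ is the law of $\pi(\omega)$ when the letters $\omega_n$ are independent and uniform. Thus $\operatorname{supp}\mu=K$.
\end{definition}

\begin{definition}[Dimensions]
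Let $\mathcal D_r$ be the grid of half-open cubes of side $r$.
\begin{enumerate}
\item For a bounded set $E$, let $\cN(E,r)$ be the number of cubes of $\mathcal D_r$ that meet $E$. The lower and upper limits of $\log\cN(E,r)/\log(1/r)$ as $r\to0$ are $\lbd E$ and $\ubd E$.
\item For a compactly supported probability measure $\nu$ and $q\in[0,\infty)\setminus\{1\}$, set
$$H_q(\nu,r):=\frac1{1-q}\log\sum_{Q\in\mathcal D_r,\ \nu(Q)>0}\nu(Q)^q.$$
The lower and upper limits of $H_q(\nu,r)/\log(1/r)$ are the \emph{R\'enyi dimensions} $\underline D_q(\nu)$ and $\overline D_q(\nu)$, also called $L^q$ dimensions.
\end{enumerate}
A dimension \emph{exists} if its lower and upper values agree.
\end{definition}

\noindent\textbf{Remark:} For $q=0$ we get the box dimensions of the support. For $q=2$ we get the \emph{correlation dimensions}, since $\sum_Q\nu(Q)^2$ is comparable to $\int\nu(B(x,r))\,d\nu(x)$.

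\begin{lemma}[R\'enyi entropy]\label{ent}
Let $q\in[0,\infty)\setminus\{1\}$.
\begin{enumerate}
\item $-\log\max_{Q\in\mathcal D_r}\nu(Q)\le H_q(\nu,r)\le H_0(\nu,r)$.
\item If every atom of a partition is split into at most $M$ pieces of positive measure, then the entropy of order $q$ increases by an amount in $[0,\log M]$. In particular, moving a random point by $O(r)$ changes $H_q(\cdot,r)$ by $O(1)$.
\item Let $\nu'$ be a probability measure with $\nu\ge p\nu'$, $p>0$. Then
\begin{align*}
H_q(\nu,r)&\ge H_q(\nu',r)-\tfrac q{1-q}\log\tfrac1p&&\text{if }q<1,\\
H_q(\nu,r)&\le H_q(\nu',r)+\tfrac q{q-1}\log\tfrac1p&&\text{if }q>1.
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
The number $e^{-H_q}$ is the power mean of order $q-1$ of the masses $\nu(Q)$, with weights $\nu(Q)$. This gives (1). If $p=p_1+\dots+p_M$, then $\sum p_i^q$ lies between $p^q$ and $M^{1-q}p^q$. This gives the first part of (2). For the second part, use the partition that records the cubes of both the old and the new point. Item (3) follows from $\sum\nu(Q)^q\ge p^q\sum\nu'(Q)^q$.
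\end{proof}

Recall that an irrational $t$ is a \emph{Liouville number} if for every $k$ there is a fraction $j/\ell$ with $\ell\ge2$ and $|t-j/\ell|\le\ell^{-k}$.

\begin{lemma}[Two kinds of scales]\label{arith}
Let $b\ge2$ be an integer and let $t\in(0,1)$ be irrational.
\begin{enumerate}
\item For infinitely many $m$, the $b^{2m}$ numbers $U+tV$, with integers $0\le U,V<b^m$, are pairwise at least $\frac12b^{-m-1}$ apart.
\item If $t$ is a Liouville number, then along a sequence $n\to\infty$ there are fractions $j/\ell\in[0,1]$ with $|t-j/\ell|\le b^{-n}$ and $\log\ell=o(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Infinitely many reduced fractions satisfy $|t-j/\ell|<1/(2\ell^2)$. Given one, choose $m$ with $b^m\le\ell<b^{m+1}$. For integers $U,V$ with $0<|V|<\ell$ we have $|U+Vj/\ell|\ge1/\ell$, and so $|U+tV|\ge1/(2\ell)$. If $V=0$ and $U\ne0$, then $|U+tV|\geq1$. Apply this to differences.

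(2) Take $j/\ell$ as in the definition, put $n:=\lfloor k\log_b\ell\rfloor$, and let $k\to\infty$.
\end{proof}

Unless stated otherwise, constants $C$ and $O(1)$ may depend on the base $b$, but not on the scale.

\section{A self-affine set without box dimension}

\begin{definition}[The comb system]\label{comb}
Fix an integer $b\ge2$ and $t\in[0,1]$. The \emph{comb system} consists of the $2b^2$ maps
\begin{align*}
A_{u,v}(x,y)&:=\big(b^{-2}x,\ b^{-1}(y+u+tv)\big),\\
B_{u,v}(x,y)&:=\big(b^{-1}(x+u),\ b^{-1}(x+u)+b^{-30}(y-x)\big),
\end{align*}
indexed by the integers $0\le u,v<b$. We call $A$ or $B$ the \emph{kind} of a letter. We write $\pi_t$, $K_t$, $\mu_t$ for the coding map, the set and the measure.
\end{definition}

\noindent\textbf{Remarks:}
\begin{enumerate}
\item All the maps are contractions, and they map $R:=[0,1]\times[0,2]$ into itself. The map $B_{u,v}$ does not depend on $v$, so for $b=2$ we get the six maps of the introduction.
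\item The linear parts multiply vertical vectors by factors at most $1/b$, and $t$ enters only through vertical translations. Hence
\begin{equation}\label{lip}
|\pi_t(\omega)-\pi_{t'}(\omega)|\le\sum_{i\ge1}(b-1)b^{-i}|t-t'|=|t-t'|.
\end{equation}
\item The maps of kind $B$ generate the diagonal segment from $(0,0)$ to $(1,1)$. The words of length $m$ in the maps of kind $A$ send it to a comb of parallel, almost vertical segments.
\end{enumerate}

\subsection{Scales at which the parameter is almost rational}

\begin{prop}\label{rat}
There is $C=C(b)$ such that whenever $n\geq1$, $j/\ell\in[0,1]$ and $|t-j/\ell|\le b^{-n}$,
$$\cN(K_t,b^{-n})\le C\,\ell\,n\,b^{7n/6}.$$
\end{prop}
\begin{proof}
By \eqref{lip} we may assume that $t=j/\ell$.

\textbf{Step 1: There are few patterns.} A \emph{pattern} is a finite word in the $b+1$ symbols $\mathsf A,\mathsf B_0,\dots,\mathsf B_{b-1}$. The pattern of a composition of maps is obtained by replacing $A_{u,v}$ with $\mathsf A$ and $B_{u,v}$ with $\mathsf B_u$. Define the horizontal and vertical contractions
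$$a(\mathsf A):=b^{-2},\quad d(\mathsf A):=b^{-1},\qquad a(\mathsf B_u):=b^{-1},\quad d(\mathsf B_u):=b^{-30},$$
and extend them multiplicatively to patterns.

Let $\mathcal W$ be the set of patterns $w$ such that $d(w)\le b^{-n}$, and no proper prefix of $w$ has this property. Each $w\in\mathcal W$ has length at most $n$, and $d(w)>b^{-n-30}$. The sum of $d^{1/6}$ over the symbols is
$$b^{-1/6}+b\cdot b^{-5}\le2^{-1/6}+2^{-4}<1.$$
No element of $\mathcal W$ is a prefix of another, so $\sum_{w\in\mathcal W}d(w)^{1/6}\le1$. Therefore
\begin{equation}\label{few}
\#\mathcal W\le b^{n/6+5}.
\end{equation}

Fix $w=w_1\cdots w_k\in\mathcal W$. Let $G_w$ be the composition with pattern $w$ in which every map of kind $A$ is $A_{0,0}$. The compositions with pattern $w$ are the vertical translates $G_w+(0,s)$, $s\in S_w$, where
$$S_w:=\Big\{\sum_{i:\,w_i=\mathsf A}d(w_1\cdots w_i)(u_i+tv_i):\ 0\le u_i,v_i<b\Big\}.$$
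As $w$ ranges over $\mathcal W$, the sets $G_w(R)+(0,s)$ cover $K_t$. Put
$$\lambda(w):=\max_{w=w'w''}d(w')\,a(w''),$$
where $w'$ or $w''$ may be empty.

\textbf{Step 2: The number of translates.} Take a splitting $w=w'w''$ that attains $\lambda(w)$. In the sum that defines an element of $S_w$, the terms coming from $w'$ add up to an integer multiple of $d(w')/\ell$ lying in $[0,2]$. So they give at most $3\ell/d(w')$ values. Each symbol $\mathsf A$ in $w''$ allows $b^2=1/a(\mathsf A)$ choices, so the other terms give at most $1/a(w'')$ values. Hence
\begin{equation}\label{transl}
\#S_w\le3\ell/\lambda(w).
\end{equation}

\textbf{Step 3: The size of a translate.} The linear part of $G_w$ is lower triangular. Its diagonal entries are $a(w)$ and $d(w)$, and its third entry is
$$c(w)=\sum_{i:\,w_i\ne\mathsf A}d(w_1\cdots w_{i-1})\,(b^{-1}-b^{-30})\,a(w_{i+1}\cdots w_k).$$
The $i$-th term is at most $d(w_1\cdots w_{i-1})\,a(w_i\cdots w_k)\le\lambda(w)$. Thus $0\le c(w)\le n\lambda(w)$, and also $a(w)\le\lambda(w)$. So the segment $G_w([0,1]\times\{0\})$ has length at most $2n\lambda(w)$. The parallelogram $G_w(R)$ lies within $2d(w)\le2b^{-n}$ of this segment. Since $\lambda(w)\ge d(w)>b^{-n-30}$, every translate of $G_w(R)$ meets at most $Cn\lambda(w)b^n$ squares of $\mathcal D_{b^{-n}}$.

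Multiply this bound by \eqref{transl}. The factor $\lambda(w)$ cancels, so each pattern accounts for at most $3C\ell nb^n$ squares. Now use \eqref{few}.
\end{proof}

\subsection{Scales at which the parameter is far from the rationals}

\begin{prop}\label{irr}
If $t\in(0,1)$ is irrational and $0\le q<1$, then
$$\overline D_q(\mu_t)\ge\frac43-\frac q{(1-q)\log_2b}.$$
In particular $\ubd K_t\ge\frac43$.
\end{prop}
\begin{proof}
Let $m$ be as in Lemma \ref{arith}(1). Let $\nu'$ be the law of $(x,y)=\pi_t(\omega)$, conditioned on the event that the first $m$ letters are of kind $A$ and the next $2m$ are of kind $B$. Then $\mu_t\ge2^{-3m}\nu'$.

Each map of kind $B$ multiplies $y-x$ by $b^{-30}$. So on this event
$$x=b^{-2m}s,\qquad y=b^{-m}(s+e+U+tV),$$
where $|e|\le2b^{-2m}$ and $0\le s-Wb^{-2m}\le b^{-2m}$. Here $U,V,W$ are the integers whose base $b$ expansions are formed by the digits $u,v$ of the first $m$ letters and the digits $u$ of the next $2m$ letters. The triple $(U,V,W)$ is uniform on $[0,b^m)^2\times[0,b^{2m})$.

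Suppose that $(x,y)$ lies in a given square $Q$ of side $b^{-3m}$. Then
$$U+tV=b^my-b^{2m}x-e$$
lies in a given interval of length $O(b^{-m})$. By the choice of $m$, this leaves $O(1)$ pairs $(U,V)$. For each such pair, $s=b^my-U-tV-e$ lies in a given interval of length $O(b^{-2m})$, which leaves $O(1)$ values of $W$. Thus $\nu'(Q)\le Cb^{-4m}$. By Lemma \ref{ent},
$$H_q(\mu_t,b^{-3m})\ge4m\log b-\tfrac q{1-q}\,3m\log2-O(1).$$
Divide by $3m\log b$ and let $m\to\infty$.
\end{proof}

\begin{theorem}[Non-existence of the box dimension]\label{main}
For every $b\ge2$ and every Liouville number $t\in(0,1)$,
$$\lbd K_t\le\frac76<\frac43\le\ubd K_t.$$
\end{theorem}
\begin{proof}
Apply Proposition \ref{rat} along the scales of Lemma \ref{arith}(2) to get the first inequality. The last one is Proposition \ref{irr}.
\end{proof}

\noindent\textbf{Remark:} The Liouville numbers form a residual set, so in this family the box dimension fails to exist for a Baire generic parameter. The exponent $30$ serves only to make the patterns few. With a larger exponent, the same proof replaces $\frac76$ by any prescribed number greater than $1$.

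\section{R\'enyi dimensions}

For $q<1$ the entropy $H_q$ is governed by the part of the measure that is most spread out, and the comb system suffices. For $q>1$ it is governed by the most concentrated part, and we use a second system.

\begin{prop}\label{large}
Let $t\in(0,1)$ be a Liouville number, and let $\nu_t$ be the self-affine measure of the $2b^2$ maps
$$A'_{u,v}(x,y):=\big(b^{-4}x,\ b^{-1}(y+u+tv)\big),\qquad B'_{u,v}(x,y):=\big(b^{-1}(x+u),\ b^{-1}y\big),$$
where $0\le u,v<b$. Then for every $q>1$,
$$\underline D_q(\nu_t)\le\frac14+\frac q{(q-1)\log_2b},\qquad\overline D_q(\nu_t)\ge\frac12.$$
\end{prop}
\begin{proof}
These maps also send $R$ into itself and satisfy \eqref{lip}. Write $(x,y)$ for the random point.

Let $n$ and $j/\ell$ be as in Lemma \ref{arith}(2). By Lemma \ref{ent}(2), replacing $t$ by $j/\ell$ changes $H_q(\nu_t,b^{-n})$ by $O(1)$, so we make this replacement. Put $k:=\lceil n/4\rceil$. Consider the event that the first $k$ letters are of kind $A'$ and the next $n-k$ are of kind $B'$. It has probability $2^{-n}$. On it, $0\le x\le b^{-n}$, and $y$ lies within $2b^{-n}$ of $[0,2]\cap\ell^{-1}b^{-k}\Z$. So the conditioned measure is carried by at most $C\ell b^{n/4}$ squares of side $b^{-n}$. By Lemma \ref{ent},
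$$H_q(\nu_t,b^{-n})\le\tfrac n4\log b+\log\ell+\tfrac q{q-1}\,n\log2+O(1).$$
This proves the first inequality.

Now let $m$ be as in Lemma \ref{arith}(1), and let $Q$ be a square of $\mathcal D_{b^{-2m}}$. We claim that $\nu_t(Q)\le Cb^{-m}$, which gives the second inequality. Condition on the kinds of the first $m$ letters and on all later letters. Let $k$ be the number of letters of kind $A'$ among the first $m$. Then $y$ depends only on the digits of these $k$ letters, and $x$ only on the digits of the other $m-k$. So $x$ and $y$ are conditionally independent.

Up to an additive constant, $y=b^{-m}(U+tV)$, where $(U,V)$ is uniform on a set of $b^{2k}$ integer points of $[0,b^m)^2$. Hence $y$ falls in the vertical side of $Q$ with probability at most $Cb^{-2k}$. This is enough if $2k\ge m$.

If $2k<m$, consider the first $m-2k$ letters of kind $B'$. They write their digits $u$ into distinct base $b$ places of $x$, none deeper than $4k+(m-2k)\le2m$. Given the other digits, $x$ is therefore uniform on $b^{m-2k}$ points that are at least $b^{-2m}$ apart. It falls in the horizontal side of $Q$ with probability at most $b^{-(m-2k)}$. The product of the two bounds is $Cb^{-m}$.
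\end{proof}

\begin{theorem}[Only the order one survives]\label{renyi}
For every $q\in[0,\infty)\setminus\{1\}$ there is an affine system in the plane whose measure $\mu$ satisfies $\underline D_q(\mu)<\overline D_q(\mu)$.
\end{theorem}
\begin{proof}
Take $t$ Liouville and $\log_2b>6q/|1-q|$. If $q>1$, use Proposition \ref{large}. If $q<1$, then $\underline D_q(\mu_t)\le\lbd K_t\le\frac76$ by Theorem \ref{main}, while $\overline D_q(\mu_t)>\frac76$ by Proposition \ref{irr}.
\end{proof}

\section{Horseshoes and dimension product structure}

\subsection{Horseshoes without box dimension}
The systems above have overlaps. One extra coordinate, contracted very strongly, removes them at an arbitrarily small cost in dimension.

\begin{definition}[Affine horseshoes]
An \emph{affine horseshoe} of a diffeomorphism $f$ is a locally maximal hyperbolic set $\Lambda$ on which $f$ is conjugate to a full shift, and which lies in a chart where $f$ is locally affine near $\Lambda$ and the hyperbolic splitting is constant. Its \emph{slices} at $p\in\Lambda$ are $\Lambda^u_p:=W^u_{\rm loc}(p)\cap\Lambda$ and $\Lambda^s_p:=W^s_{\rm loc}(p)\cap\Lambda$.
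\end{definition}

\begin{lemma}[Realization]\label{real}
Let $(F_i)_{i<N}$ and $(F'_i)_{i<N}$ be affine systems on $\R^k$ and $\R^l$, where $k,l\ge0$, with sets $K,K'$ and measures $\mu,\mu'$. Let $\delta>0$, and let $M$ be a closed manifold with $\dim M\ge k+l+2$. Then some $C^\infty$ diffeomorphism of $M$ has an affine horseshoe $\Lambda$, with measure of maximal entropy $\mu_\Lambda$, such that the following holds for $\dim\in\{\dim_H,\lbd,\ubd\}$, for $D\in\{\underline D_q,\overline D_q\}$, and for all $p\in\Lambda$:
\begin{enumerate}
\item $\dim\Lambda-\dim(K\times K')$ and $D(\mu_\Lambda)-D(\mu\times\mu')$ lie in $[0,2\delta]$;
\item $\dim\Lambda^u_p-\dim K$ and $\dim\Lambda^s_p-\dim K'$ lie in $[0,\delta]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\dim M=k+l+2$, after adding coordinates on which all the $F'_i$ act by $x\mapsto x/2$. Choose $0<\epsilon<1/(N+1)$ with $\log N/\log(1/\epsilon)\le\delta$. The attractor $Z$ of the maps $z\mapsto\epsilon z+i$, $0\le i<N$, has $\ubd Z\le\delta$. Put
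$$\widetilde F_i(x,z):=(F_ix,\ \epsilon z+i).$$
Let $P$ be the product of a large closed ball of $\R^k$ with $[-1,N]$. The sets $\widetilde F_i(P)$ are pairwise disjoint and lie in the interior of $P$. The attractor $\widetilde K$ of these maps lies in $K\times Z$ and projects onto $K$, and their self-affine measure $\widetilde\mu$ projects to $\mu$. Define $\widetilde F'_i$, $P'$, $\widetilde K'$, $\widetilde\mu'$ in the same way.

Set $f:=\widetilde F_i^{-1}\times\widetilde F'_i$ near $\widetilde F_i(P)\times P'$. This maps $N$ disjoint compact convex bodies onto the $N$ disjoint bodies $P\times\widetilde F'_i(P')$, by affine maps that preserve orientation. It is isotopic to the inclusion through embeddings: shrink the bodies, move them without collisions while deforming the linear parts in $GL^+$, and expand them again. By the isotopy extension theorem \cite[Chapter 8]{Hi}, $f$ extends to a compactly supported $C^\infty$ diffeomorphism of $\R^{k+l+2}$. We place it in a chart of $M$.

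The maximal invariant set in $\bigcup_i\widetilde F_i(P)\times P'$ is $\Lambda=\widetilde K\times\widetilde K'$, and it lies in the interior of this union. It is an affine horseshoe on $N$ symbols, and $\mu_\Lambda=\widetilde\mu\times\widetilde\mu'$. Each unstable slice contains an affine copy of $\widetilde K$ and is contained in a translate of $\widetilde K$. The same holds for stable slices and $\widetilde K'$.

The statements about sets now follow from the product inequality $\dim(E\times Z)\le\dim E+\ubd Z$, which holds for all three dimensions (for $\dim_H$ see \cite[Chapter 8]{Ma}). The statement about $D$ follows from Lemma \ref{ent}(2).
\end{proof}

\begin{theorem}\label{horse}
Let $M$ be a closed manifold with $\dim M\ge4$.
\begin{enumerate}
\item Some $C^\infty$ diffeomorphism of $M$ has an affine horseshoe $\Lambda$ such that neither $\Lambda$ nor any of its unstable slices has a box dimension.
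\item For every $q\in[0,\infty)\setminus\{1\}$, some $C^\infty$ diffeomorphism of $M$ has an affine horseshoe with $\underline D_q(\mu_\Lambda)<\overline D_q(\mu_\Lambda)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Lemma \ref{real}, with $k=2$, $l=0$ and $\delta$ small, to the systems of Theorems \ref{main} and \ref{renyi}.
\end{proof}

\noindent\textbf{Remark:} The set $\widetilde K$ behind (1) is a self-affine set in $\R^3$ which satisfies the strong separation condition and has no box dimension.

\subsection{Products and upper box dimension}

\begin{prop}\label{boxprod}
Let $b=2$, $t:=\sum_{k\ge1}2^{-(2k)!}$ and $t':=\sum_{k\ge1}2^{-(2k+1)!}$. Then
$$\ubd(K_t\times K_{t'})\le\ubd K_t+\ubd K_{t'}-\tfrac16.$$
\end{prop}
\begin{proof}
Let $(j+1)!\le n<(j+2)!$ with $j\ge2$. One of the two series contains the term $2^{-j!}$. Its sum is within $2\cdot2^{-(j+2)!}\le2^{-n}$ of a fraction with denominator $2^{j!}\le2^{n/(j+1)}$. By Proposition \ref{rat}, at every scale $2^{-n}$ one of the two sets meets at most $2^{(7/6+o(1))n}$ squares. Therefore
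$$\ubd(K_t\times K_{t'})\le\tfrac76+\max\{\ubd K_t,\ubd K_{t'}\}.$$
Both parameters are irrational, so the smaller of the two upper box dimensions is at least $\frac43$ by Proposition \ref{irr}.
\end{proof}

\subsection{Products and Hausdorff dimension}\label{haus}
For Hausdorff dimension we need a gain at all small scales, and a different system. Its first two coordinates are contracted at different speeds, so at a given scale they have read different numbers of letters. This allows a gain, which a telescoping argument shows cannot be sustained in a single copy of the set. Two copies that are out of phase can sustain it. The other four coordinates receive a surplus of entropy, and they keep the letter frequencies near a fixed value.

\begin{definition}[The spiral system]
Let $J$ be a positive integer, let $\rho:=1/(4J)$, let $b\geq 2$ be a perfect $4J$-th power, and let $t\in[0,1]$. A \emph{step} is a pair $(\xi,\eta)\in\{-1,0,1\}^2$. To each step we attach the following rates.
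$$\begin{array}{c|cccc}
i&1&2&3,4&5,6\\\hline
\chi_i&4&4+2\xi&4&4\\
h_i&2+\eta&2+\xi-\eta&4+2\rho\pm2\xi&4+2\rho\pm2\eta
\end{array}$$
The system acts on $\R^6$. For each step and each choice of integer digits it contains the map
\begin{align*}
x_i&\mapsto b^{-\chi_i}(x_i+u_i),&&0\le u_i<b^{h_i},&&i=1,2,\\
x_i&\mapsto b^{-4}(x_i+u_i+tv_i),&&0\le u_i,v_i<b^{h_i/2},&&i=3,\dots,6.
\end{align*}
\end{definition}

Note that $0\le h_i\le\chi_i$ for $i\le2$, and that $0\le h_i/2\le4$ for $i\ge3$. So the digits are genuine digits in base $b^{\chi_i}$, and the attractor $K$ lies in $[0,2]^6$.

An infinite sequence of steps defines a walk $(X(\tau),Y(\tau))$, $\tau\ge0$, by linear interpolation of its partial sums. Both $X$ and $Y$ are $1$-Lipschitz. For $\tau\ge0$ let $\tau'$ be the unique solution of
$$\tau'+\tfrac12X(\tau')=\tau,\qquad\text{and put}\qquad\Gamma(\tau):=Y(\tau)-Y(\tau').$$
The map $\tau\mapsto\tau'$ is $2$-Lipschitz, and $\tau'\le2\tau$. From $2|\tau-\tau'|=|X(\tau')|\le|X(\tau)|+|\tau-\tau'|$ we get
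\begin{equation}\label{delay}
|\Gamma(\tau)|\le|\tau-\tau'|\le|X(\tau)|.
\end{equation}

The second coordinate is contracted to the scale $b^{-4n}$ after $n'$ letters, up to rounding. Every other coordinate needs $n$ letters. The sums of the $h_i$ up to these times are, with an error $O(1)$ for $i=2$,
\begin{equation}\label{sums}
2n+Y(n),\qquad2n-Y(n'),\qquad4n+2\rho n\pm2X(n),\qquad4n+2\rho n\pm2Y(n).
\end{equation}

\begin{lemma}\label{up}
For every $t\in[0,1]$ we have $\dim_HK\le5+12\rho^2+\log_b3$.
\end{lemma}
\begin{proof}
Put
$$G(\tau):=\Gamma(\tau)-2(|X(\tau)|-\rho\tau)^+-2(|Y(\tau)|-\rho\tau)^+.$$
Fix the first $2n$ steps. They determine $G(n)$. For the points of $K$ with these steps, the number of intervals of length $b^{-4n}$ needed in each coordinate is at most $C$ times $b$ raised to the corresponding power in \eqref{sums}. It is also at most $Cb^{4n}$. We use the first bound for $i\le2$, and the better of the two for $i\ge3$. It follows that these points are covered by $Cb^{20n+G(n)}$ cubes of side $b^{-4n}$.

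We claim that $\liminf_nG(n)/n\le48\rho^2$ for every walk. Otherwise, since $G$ is Lipschitz, there is $\gamma>48\rho^2$ such that $G(\tau)\ge\gamma\tau$ for all large real $\tau$. By \eqref{delay},
$$0<G(\tau)\le\min\{|X(\tau)|,\ 2\rho\tau-|X(\tau)|\}-2(|Y(\tau)|-\rho\tau)^+.$$
The minimum is at most $\rho\tau$. Hence $|X(\tau)|\le2\rho\tau$ and $|Y(\tau)|\le2\rho\tau$. Also $\Gamma(\tau)\ge\gamma\tau$.

Take $\tau_0$ large and put $\tau_{k+1}:=\tau_k'$. By \eqref{delay}, $|\tau_{k+1}-\tau_k|\le\tau_k/(2J)$, so $\tau_0/2\le\tau_k\le2\tau_0$ for $k\le J$. The sum of the $\Gamma(\tau_k)$ telescopes:
$$\tfrac12J\gamma\tau_0\le\sum_{k<J}\Gamma(\tau_k)=Y(\tau_0)-Y(\tau_J)\le6\rho\tau_0.$$
Thus $\gamma\le12\rho/J=48\rho^2$. This contradiction proves the claim.

Let $\gamma>48\rho^2$. For each $n$, take the union of the above covers over all choices of $2n$ steps with $G(n)\le\gamma n$. It consists of at most $C\,81^nb^{(20+\gamma)n}$ cubes of side $b^{-4n}$. By the claim, every point of $K$ lies in infinitely many of these unions. Hence $\dim_HK\le(20+\gamma+\log_b81)/4$.
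\end{proof}

\begin{lemma}\label{low}
There is an absolute constant $c>0$ such that if $\rho\le c^2$, then for Lebesgue almost every $t$,
$$\dim_H(K\times K)\ge10+c\rho/16.$$
\end{lemma}
\begin{proof}
Let $c<1/4$ be small, and put $\psi(\tau):=(c/\rho)\log\tau$. The spiral $\rho\tau(\cos\psi,\sin\psi)$ has speed at most $\rho+c\le2c$. Rounding its coordinates down at integer times gives a walk $(X,Y)$ with admissible steps, at bounded distance from the spiral.

Let $\tau$ be large. The implied constants in this paragraph are absolute. By \eqref{delay}, $|\tau-\tau'|\le\rho\tau+O(1)$. So between $\tau'$ and $\tau$ the angle $\psi$ varies by $O(c)$, and the vertical speed $\rho\sin\psi+c\cos\psi$ of the spiral equals $c\cos\psi(\tau)+O(c^2)$. Moreover
$$\tau-\tau'=\tfrac12X(\tau')=\tfrac12\rho\tau\big(\cos\psi(\tau)+O(c)\big).$$
Multiplying, we obtain $\Gamma(\tau)=\frac12c\rho\tau(\cos^2\psi(\tau)+O(c))$.

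Define a second walk in the same way, with $\psi+\pi/2$ in place of $\psi$. Its function $\Gamma^*$ satisfies the same formula with $\sin^2\psi$. We fix $c$ so small that for all large $\tau$,
\begin{equation}\label{gain}
\Gamma(\tau)+\Gamma^*(\tau)\ge c\rho\tau/4.
\end{equation}

Choose a random point of $K\times K$ by following the first walk in the first factor and the second walk in the second, with independent uniform digits. Its twelve coordinates are independent.

Consider first the four coordinates with $i\le2$. Distinct strings of digits give distinct base $b$ expansions. By \eqref{sums} and \eqref{gain}, their joint law gives every cube of side $b^{-4n}$ mass at most
$$Cb^{-8n-\Gamma(n)-\Gamma^*(n)}\le C'(b^{-4n})^{2+c\rho/16}.$$

Each of the other eight coordinates has the form $U+tV$, where $U$ and $V$ are the numbers with digits $u_i$ and $v_i$ in base $b^4$. Both walks satisfy $|X(n)|,|Y(n)|\le\rho n+1$. So by \eqref{sums}, the law of $(U,V)$ gives every square of side $b^{-4n}$ mass at most $Cb^{-4n}$. It therefore has finite $s$-energy for every $s<1$. The energy form of Marstrand's projection theorem \cite[Chapter 9]{Ma} says that if a finite measure in the plane has finite $s$-energy, $s<1$, then so does its image under $(U,V)\mapsto U+tV$ for almost every $t$. For almost every $t$, then, each of the eight laws has lower local dimension at least $1$ almost everywhere.

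The product measure thus has lower local dimension at least $2+c\rho/16+8$ almost everywhere. The mass distribution principle finishes the proof.
\end{proof}

\begin{theorem}[Failure of dimension product structure]\label{product}
Let $M$ be a closed manifold.
\begin{enumerate}
\item If $\dim M\ge6$, some $C^\infty$ diffeomorphism of $M$ has an affine horseshoe with
$$\ubd\Lambda<\ubd\Lambda^u_p+\ubd\Lambda^s_p\quad\text{for all }p\in\Lambda.$$
\item If $\dim M\ge14$, some $C^\infty$ diffeomorphism of $M$ has an affine horseshoe with
$$\dim_H\Lambda>\dim_H\Lambda^u_p+\dim_H\Lambda^s_p\quad\text{for all }p\in\Lambda.$$
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), apply Lemma \ref{real} with $\delta<1/12$ to the two systems of Proposition \ref{boxprod}.

For (2), choose $J$ and then $b$ so large that $\rho\le c^2$ and $24\rho^2+2\log_b3<c\rho/16$. Choose $t$ as in Lemma \ref{low}. Together with Lemma \ref{up} this gives $\dim_H(K\times K)>2\dim_HK$. Apply Lemma \ref{real} to two copies of the spiral system, with $\delta$ small.
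\end{proof}

\section{The correlation dimension of an SRB measure}

A horseshoe is invisible to Lebesgue typical orbits. We now build the system of Proposition \ref{large} into an attractor. The digits must then vary smoothly, so they are not always integers, and we replace Lemma \ref{arith}(1) with an average over $t$.

\begin{definition}[The solenoid]
Let $b:=2^{100}$ and $\T:=\R/\Z$. Let $E(\sigma,\xi,\eta):=(4\sigma,b\xi,b\eta)$ on $\T^3$. Choose the following smooth maps.
\begin{enumerate}
\item $\phi:\T\to[0,b/2]$ equals the integer $b\operatorname{dist}(j/b,\Z)$ on each interval $[j/b,(j+\frac12)/b]$, and is monotone on each complementary interval.
\item $\alpha,\beta:\T\to[0,1]$ satisfy $\max\{\alpha,\beta\}\equiv1$. Moreover $(\alpha,\beta)=(1,0)$ on $[0,\frac14]$ and $(\alpha,\beta)=(0,1)$ on $[\frac12,\frac34]$. We put $a:=b^{-4+3\beta}$.
\item $e:\T^3\to\R^6$ is an embedding.
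\end{enumerate}
For $t\in[0,1]$, $\theta=(\sigma,\xi,\eta)$ and $(x,y,z)\in\R\times\R\times\R^6$, set
$$f_t(\theta,x,y,z):=\Big(E\theta,\ a(\sigma)\big(x+\beta(\sigma)\phi(\xi)\big),\ \frac{y+\alpha(\sigma)(\phi(\xi)+t\phi(\eta))}b,\ \epsilon z+e(\theta)\Big).$$
\end{definition}

Fix a large closed ball $P\subset\R^8$, and then a small $\epsilon\in(0,(4b^2)^{-100}]$. The map $f_t$ is a local diffeomorphism of $\T^3\times P$ into its interior. It is injective for small $\epsilon$, because $e$ separates the points of each fibre of $E$ uniformly. The base is expanded and the fibres are contracted. So, as for the usual solenoid, $\bigcap_nf_t^n(\T^3\times P)$ is a mixing hyperbolic attractor, conjugate to the natural extension of $E$. Its SRB measure $m_t$ is the lift of Lebesgue measure on $\T^3$.

\begin{theorem}\label{srb}
For a residual set of $t\in[0,1]$,
$$\underline D_2(m_t)\le3.33<3.47\le\overline D_2(m_t).$$
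\end{theorem}
\begin{proof}
Throughout the proof $r=b^{-n}$, where $n$ is a multiple of $4$.

\textbf{Step 1: Reduction to the plane.} Let $\theta_0$ be uniform on $[0,1)^3$. Put $\theta_k=(\sigma_k,\xi_k,\eta_k):=\operatorname{diag}(4,b,b)^{-1}(\theta_{k-1}+j_k)$, where the $j_k$ are independent and uniform on $\{0,\dots,3\}\times\{0,\dots,b-1\}^2$. Then $m_t$ is the law of $(\theta_0,X,U+tV,Z)$, where
\begin{align*}
X&=\sum_{k\ge1}a(\sigma_1)\cdots a(\sigma_k)\beta(\sigma_k)\phi(\xi_k),&Z&=\sum_{k\ge1}\epsilon^{k-1}e(\theta_k),\\
U&=\sum_{k\ge1}b^{-k}\alpha(\sigma_k)\phi(\xi_k),&V&=\sum_{k\ge1}b^{-k}\alpha(\sigma_k)\phi(\eta_k).
\end{align*}
The variables $X,U,V$ take values in $[0,1]$.

For fixed $(j_k)$, all four variables are uniformly Lipschitz in $\theta_0$. So replacing $\theta_0$ by the corner of its cube in $\mathcal D_r$ changes $H_2(m_t,r)$ by $O(1)$. Given this corner, $Z$ lies in one of $O(r^{-0.01})$ cubes, by the choice of $\epsilon$. Let $\nu_{t,\theta}$ be the law of $(X,U+tV)$ when $\theta_0=\theta$. Let $I_t(r)$ be the average of $\sum_{Q\in\mathcal D_r}\nu_{t,\theta}(Q)^2$ over the $r^{-3}$ corners $\theta$. By Lemma \ref{ent}(2),
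\begin{equation}\label{red}
-O(1)\le H_2(m_t,r)-3\log\tfrac1r+\log I_t(r)\le0.01\log\tfrac1r+O(1).
\end{equation}

\textbf{Step 2: Rational parameters.} Let $t=j/\ell$. A quarter of the corners have $\xi_0,\eta_0\in[0,\frac12)$. Fix one of them, and consider the event
$$\sigma_k\in[0,\tfrac14)\text{ and }\xi_k,\eta_k\in[0,\tfrac12)\text{ for }1\le k\le\tfrac n4,\qquad\sigma_k\in[\tfrac12,\tfrac34)\text{ for }\tfrac n4<k\le n.$$
Its probability is $4^{-n}4^{-n/4}\ge8^{-n}$. On it, $\phi(\xi_k)$ and $\phi(\eta_k)$ are integers for $k\le n/4$. Hence $0\le X\le r$, and $U+tV$ is within $2r$ of $[0,2]\cap\ell^{-1}b^{-n/4}\Z$. So $O(\ell b^{n/4})$ squares carry $\nu_{t,\theta}$-mass at least $8^{-n}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{Irat}
I_t(r)\ge\frac{64^{-n}b^{-n/4}}{C\ell}=\frac{r^{0.31}}{C\ell}.
\end{equation}

\textbf{Step 3: Almost every parameter.} Fix $\theta_0$ and the whole sequence $(\sigma_k)$, and put $m:=n/2$. We claim that for all $x_0,u_0,v_0$,
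\begin{equation}\label{frost}
\mathbb P\big(|X-x_0|\le r,\ |U-u_0|\le\sqrt r,\ |V-v_0|\le\sqrt r\big)\le(12/b)^m.
\end{equation}
Note that $|\phi-b\operatorname{dist}(\cdot,\Z)|\le1$. So at most $12$ of the $b$ possible values of $\xi_k$ put $\phi(\xi_k)$ in a given interval of length $3$, and likewise for $\eta_k$.

Let $k_0$ be the number of indices $k\le m$ with $\alpha(\sigma_k)=1$. At such an index, $b^kU$ is the sum of $\phi(\xi_k)$, a number determined by the earlier steps, and a remainder in $[0,1]$. The same holds for $b^kV$ and $\phi(\eta_k)$. Since $b^k\sqrt r\le1$, the event in \eqref{frost} confines $\phi(\xi_k)$ and $\phi(\eta_k)$ to intervals of length $3$ that are determined by the earlier steps. This has conditional probability at most $(12/b)^2$. If $2k_0\ge m$, then \eqref{frost} follows.

Suppose that $2k_0<m$. At the other indices $k\le m$ we have $\beta(\sigma_k)=1$ and $a(\sigma_k)=1/b$. At the first $m-2k_0$ of them,
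$$a(\sigma_1)\cdots a(\sigma_k)\ge b^{-4k_0-(m-2k_0)}\ge r.$$
So the condition on $X$ confines $\phi(\xi_k)$ in the same way, which has conditional probability at most $12/b$. Multiplying all these conditional probabilities gives \eqref{frost}.

Let $(\Delta X,\Delta U,\Delta V)$ be the difference of two copies of $(X,U,V)$ that share $\theta_0=\theta$ and $(\sigma_k)$, and are otherwise independent. By convexity of the square,
$$\sum_Q\nu_{t,\theta}(Q)^2\le\mathbb P\big(|\Delta X|\le r,\ |\Delta U+t\Delta V|\le r\big).$$
Suppose that $\max\{|\Delta U|,|\Delta V|\}>\sqrt r$. If some $t\in[0,1]$ satisfies $|\Delta U+t\Delta V|\le r$, then $|\Delta V|\ge\sqrt r/2$. So the set of such $t$ has length at most $4\sqrt r$. The remaining case is bounded by \eqref{frost}. Thus
$$\int_0^1I_t(r)\,dt\le4\sqrt r+(12/b)^{n/2}\le5\cdot12^{n/2}\sqrt r.$$
Since $\sqrt{12}<4$, the Borel--Cantelli lemma shows that for almost every $t$ and all large $n$,
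\begin{equation}\label{Iae}
I_t(r)\le4^n\sqrt r=r^{0.48}.
\end{equation}

\textbf{Step 4: Generic parameters.} Put $R_n(t):=H_2(m_t,r)/\log(1/r)$. By \eqref{red}, \eqref{Irat} and \eqref{Iae}, $\limsup_nR_n(t)\le3.32$ for rational $t$, and $\liminf_nR_n(t)\ge3.48$ for almost every $t$. Moving $t$ by at most $r$ changes $R_n(t)$ by $O(1/n)$, by Lemma \ref{ent}(2). So for every $n_0$, each of the sets
$$\{t:R_n(t)\le3.33\text{ for some }n\ge n_0\},\qquad\{t:R_n(t)\ge3.47\text{ for some }n\ge n_0\}$$
contains an open dense subset of $[0,1]$. Their intersection over all $n_0$ is residual, and the theorem holds on it.
\end{proof}

\noindent\textbf{Remarks:}
\begin{enumerate}
\item The measures in Theorems \ref{horse} and \ref{srb} are exact dimensional, and have asymptotic local product structure, by \cite{BPS}. The oscillations come from sets whose measure at scale $r$ is a positive power of $r$. Such sets are among those discarded in \cite{BPS,BO}.
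\item Horseshoes on surfaces have a box dimension \cite{PV}, and Theorem \ref{horse} covers every dimension from four on. We do not settle dimension three. Nor do we settle whether a hyperbolic attractor always has a box dimension.
\end{enumerate}

\begin{thebibliography}{BBFLX}

\bibitem[BBFLX]{BBFLX} S.~Baker, A.~Banaji, D.-J.~Feng, C.-K.~Lai and Y.~Xiong, \emph{Distinct dimensions for attractors of bi-Lipschitz iterated function systems}, preprint, 2025.

\bibitem[BFM]{BFM} S.~Baker, J.~M.~Fraser and A.~M\'ath\'e, \emph{Inhomogeneous self-similar sets with overlaps}, Ergodic Theory Dynam. Systems 39 (2019).

\bibitem[Ba]{Ba} K.~Bara\'nski, \emph{Hausdorff dimension of the limit sets of some planar geometric constructions}, Adv. Math. 210 (2007).

\bibitem[BHR]{BHR} B.~B\'ar\'any, M.~Hochman and A.~Rapaport, \emph{Hausdorff dimension of planar self-affine sets and measures}, Invent. Math. 216 (2019).

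\bibitem[BPS]{BPS} L.~Barreira, Ya.~Pesin and J.~Schmeling, \emph{Dimension and product structure of hyperbolic measures}, Ann. of Math. 149 (1999).

\bibitem[BO]{BO} S.~Ben Ovadia, \emph{Tubular dimension: leaf-wise asymptotic local product structure, and entropy and volume growth}, arXiv:2402.02496.

\bibitem[DS]{DS} T.~Das and D.~Simmons, \emph{The Hausdorff and dynamical dimensions of self-affine sponges: a dimension gap result}, Invent. Math. 210 (2017).

\bibitem[ER]{ER} J.-P.~Eckmann and D.~Ruelle, \emph{Ergodic theory of chaos and strange attractors}, Rev. Modern Phys. 57 (1985).

\bibitem[Fa88]{Fa88} K.~J.~Falconer, \emph{The Hausdorff dimension of self-affine fractals}, Math. Proc. Cambridge Philos. Soc. 103 (1988).

\bibitem[Fa89]{Fa89} K.~J.~Falconer, \emph{Dimensions and measures of quasi self-similar sets}, Proc. Amer. Math. Soc. 106 (1989).

\bibitem[Fe]{Fe} D.-J.~Feng, \emph{Dimension of invariant measures for affine iterated function systems}, Duke Math. J. 172 (2023).

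\bibitem[FW]{FW} D.-J.~Feng and Y.~Wang, \emph{A class of self-affine sets and self-affine measures}, J. Fourier Anal. Appl. 11 (2005).

\bibitem[GP]{GP} P.~Grassberger and I.~Procaccia, \emph{Measuring the strangeness of strange attractors}, Physica D 9 (1983).

\bibitem[HS]{HS} B.~Hasselblatt and J.~Schmeling, \emph{Dimension product structure of hyperbolic sets}, in Modern Dynamical Systems and Applications, Cambridge Univ. Press, 2004.

\bibitem[Hi]{Hi} M.~W.~Hirsch, \emph{Differential Topology}, Springer, 1976.

\bibitem[HR]{HR} M.~Hochman and A.~Rapaport, \emph{Hausdorff dimension of planar self-affine sets and measures with overlaps}, J. Eur. Math. Soc. 24 (2022).

\bibitem[Ju]{Ju} N.~Jurga, \emph{Nonexistence of the box dimension for dynamically invariant sets}, Anal. PDE 16 (2023).

\bibitem[Ke]{Ke} R.~Kenyon, \emph{Projecting the one-dimensional Sierpinski gasket}, Israel J. Math. 97 (1997).

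\bibitem[LG]{LG} S.~Lalley and D.~Gatzouras, \emph{Hausdorff and box dimensions of certain self-affine fractals}, Indiana Univ. Math. J. 41 (1992).

\bibitem[LY]{LY} F.~Ledrappier and L.-S.~Young, \emph{The metric entropy of diffeomorphisms, II}, Ann. of Math. 122 (1985).

\bibitem[LPTX]{LPTX} J.~Li, W.~Pan, Y.~Tong and D.~Xu, \emph{Dimensions of surface repellers and attractors of non-linear planar IFSs}, arXiv:2608.30744.

\bibitem[Ma]{Ma} P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge Univ. Press, 1995.

\bibitem[MPR]{MPR} R.~Mohammadpour, F.~Przytycki and M.~Rams, \emph{Hausdorff and packing dimensions and measures for nonlinear transversally non-conformal thin solenoids}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[PV]{PV} J.~Palis and M.~Viana, \emph{On the continuity of Hausdorff dimension and limit capacity for horseshoes}, Lecture Notes in Math. 1331, Springer, 1988.

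\bibitem[PS]{PS} Y.~Peres and B.~Solomyak, \emph{Existence of $L^q$ dimensions and entropy dimension for self-conformal measures}, Indiana Univ. Math. J. 49 (2000).

\bibitem[Pe]{Pe} Ya.~Pesin, \emph{Dimension Theory in Dynamical Systems}, Univ. of Chicago Press, 1997.

\bibitem[Yo]{Yo} L.-S.~Young, \emph{Dimension, entropy and Lyapunov exponents}, Ergodic Theory Dynam. Systems 2 (1982).

\end{thebibliography}

\end{document}
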